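\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\GR}{\mathscr{GR}}
\newcommand{\ep}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmn}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

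\begin{document}

\title[Intersection cohomology and finite flat models]
{Intersection cohomology and moduli spaces\\ of finite flat models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, in any dimension and any ramification, the moduli spaces of finite flat models of local Galois representations are the fibers of small morphisms. As a consequence, the cohomology of Barsotti--Tate deformation spaces is given by local intersection cohomology on the stack of $\phi$-modules. For semisimple representations we compute all the Betti numbers. Their sum is a weight multiplicity for a maximal torus of a finite general linear group.
\end{abstract}

\section*{Introduction}

Fix an odd prime $p$ and a finite extension $K$ of $\mathbb{Q}_p$, with ramification index $e$ and residue field $k$ of degree $n$ over $\F_p$. Let $V_{\F}$ be a $d$-dimensional representation of $G_K$, over a finite field $\F$ of characteristic $p$, which admits a finite flat model. Raynaud proved that the model is unique when $e<p-1$ \cite[Theorem 3.3.3]{Ray}. For general $e$, Kisin \cite{Kis} constructed a projective scheme $\GR_{V_{\F},0}$ of finite flat models. It is the closed fiber of a resolution of the flat deformation ring, and its connected components control those of the generic fiber of that ring. For $d=2$, Imai \cite{Ima2} found the shape of its zeta function and the range of its dimension.

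Components, dimension and zeta function are all cohomological invariants. In this paper we study the whole cohomology, both of the moduli space and of the deformation space, for all $d$ and $e$.

We need some notation, which is explained fully in Sections \ref{sec:pre}, \ref{sec:ss} and \ref{sec:def}. Let $\mu$ be an $n$-tuple of partitions with at most $d$ parts. Let $\cC_\mu$ be the stack of mod $p$ Kisin modules with elementary divisors bounded by $\mu$. It is irreducible, of dimension $D_\mu$ say. Inverting the variable gives a proper surjection
\[
 \Theta_\mu\colon \cC_\mu\longrightarrow\cZ_\mu
\]
onto a closed substack of the stack of \'etale $\phi$-modules. Its fiber over $M$ is the Kisin variety $C_\mu(M)$. If $M$ is the $\phi$-module of $V_{\F}$, then $\GR_{V_{\F},0}$ is a disjoint union of such fibers.

A Barsotti--Tate Hodge type is a tuple $\bd=(d_{i,j})$ of integers in $[0,d]$, indexed by the $ne$ embeddings of $K$. Let $X_{\bd}$ be the geometric generic fiber of the framed flat deformation ring of $V_{\F}$ of type $\bd$, and put $D_{\bd}=\sum d_{i,j}(d-d_{i,j})$. Let $W_\mu$ be the irreducible representation of $GL_d^n$ of highest weight $\mu$. Let $N_{\mu\bd}$ be its multiplicity in
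\[
 W_{\bd}=\mathop{\boxtimes}_i\ \bigotimes_j \textstyle\bigwedge^{d_{i,j}}(\mathrm{std}).
\]
Finally, a semisimple $V_{\F}$ determines a maximal torus $\mathbb{T}$ of $GL_d(k)$, which we lift to $GL_d^n$, and a character $\theta$ of $\mathbb{T}$. We write $W^\theta$ for the $\theta$-eigenspace of a representation $W$. Our main result is as follows.

\begin{thmn}
Let $\ell\neq p$ be a prime, and let $M$ be the $\phi$-module of $V_{\F}$.
\begin{enumerate}
\item For every $\mu$ and every $\delta\geq0$, the locus in $\cZ_\mu$ over which the fiber of $\Theta_\mu$ has at least two points and dimension at least $\delta$ has codimension at least
\[
 2\delta+(p-1)(d-1).
\]
Moreover $R\Theta_{\mu*}\IC(\cC_\mu)\cong\IC(\cZ_\mu)$.
\item For every $V_{\F}$ and every $\bd$,
\[
 H^m(X_{\bd},\Ql)\cong\bigoplus_\mu
 \mathcal{H}^{m-D_{\bd}}\bigl(\IC(\cZ_\mu)\bigr)_M^{\oplus N_{\mu\bd}} .
\]
\item Suppose that $V_{\F}$ is semisimple and that $\F$ is large enough. Then $X_{\bd}$ has no cohomology in odd degrees, and $H^{2m}(X_{\bd},\Z_\ell)\cong\Z_\ell(-m)^{b_m}$. The polynomial $\sum b_mt^m$ is the explicit polynomial $P_{\bd}(t)$ of Definition \ref{def:P}, and
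\[
 \sum_m b_m=\dim W_{\bd}^{\theta}.
\]
\item Under the same assumption, the stalk of $\IC(\cZ_\mu)[-D_\mu]$ at $M$ lies in even degrees. Its Poincar\'e polynomial is the explicit polynomial $Q_\mu(t)$ of \eqref{eq:Q}, and its total dimension is $\dim W_\mu^\theta$. The zeta function of $\GR_{V_{\F},0}$ is $\prod_i(1-|\F|^iT)^{-m_i}$, with the integers $m_i$ given by \eqref{eq:zeta}.
\end{enumerate}
\end{thmn}

The case $\delta=0$ of (1) is a form of Raynaud's theorem with no condition on $e$: a finite flat model with given elementary divisor bound is unique outside codimension $(p-1)(d-1)$. This codimension is attained for $d=2$ (Remark \ref{rem:sharp}). Part (4) is an analogue of Lusztig's theorem \cite{Lus} that the stalks of intersection complexes on the affine Grassmannian have the dimensions of weight spaces. Here the algebraic torus is replaced by the finite torus $\mathbb{T}$. For $d=2$ and semisimple $V_{\F}$, we also find that the exponents $m_i$ are Betti numbers. In the irreducible case they were only known to be integers \cite{Ima2}. Parts (1) and (2) allow arbitrary wild ramification, but we give explicit formulas for the stalks only in the semisimple case.

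For $d=2$, the connected components were determined by Kisin, Gee, Hellmann and Imai \cite{Kis,Gee,Hel,Ima1}. In higher rank, Caruso \cite{Car} estimated dimensions. The closest earlier work is that of Chen and Nie \cite[Section 2]{CN}. For absolutely irreducible $V_{\F}$, they intersect a convolution version of the Kisin variety with Iwahori orbits, show that the pieces are irreducible, and compute their dimensions. Our statistic $\inv(\ep)$ is their dimension in that case. In Section \ref{sec:ss} we show that these pieces are affine spaces, treat all semisimple representations, and draw the cohomological consequences.

The stacks are due to Pappas and Rapoport \cite{PR2} and to Emerton and Gee \cite{EG}. The smooth resolution in Section \ref{sec:def} is a splitting model in the sense of \cite{PR1}. Its smoothness is known; see \cite{Bar} and the introduction of \cite{BLL}. Proving smallness by estimating a fiber product is a standard method of Springer theory.

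Section \ref{sec:pre} recalls the stacks and the geometric Satake equivalence. Section \ref{sec:ss} treats semisimple representations, by paving a variety of lattice chains by affine spaces. Section \ref{sec:gen} treats arbitrary representations, by counting pairs of lattices with a Haar measure. Section \ref{sec:def} passes to deformation rings, and Section \ref{sec:main} assembles the main theorem.

\subsection*{Notation}
We assume that $k$ embeds in $\F$. We fix a uniformizer $\pi$ of $K$ with Eisenstein polynomial $E_\pi(u)$, and let $K_\infty$ be generated by a compatible system of $p$-power roots of $\pi$. The embeddings $k\to\F$ are indexed by $i\in\Z/n$ in such a way that the Frobenius of $k\otimes_{\F_p}\F$ carries the $(i-1)$-th factor to the $i$-th.

A \emph{coweight} is a tuple $\lambda=(\lambda_i)_{i\in\Z/n}$ of nonincreasing elements of $\Z^d$. It is \emph{effective} if all its entries are nonnegative. We put
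\[
 |\lambda_i|=\sum_a\lambda_{i,a},\qquad
 D_\lambda=\sum_i\sum_{a<b}(\lambda_{i,a}-\lambda_{i,b}).
\]
We write $\nu\leq\mu$ if $|\nu_i|=|\mu_i|$ and $\mu_i$ dominates $\nu_i$ for all $i$.

Varieties and stacks over $\F$ carry their reduced structure. Their cohomology is taken over $\overline{\F}$, with coefficients $\Ql$ unless others are indicated. Intersection complexes are normalized to be perverse.

\section{Preliminaries}\label{sec:pre}

Let $\F'$ be an algebraic extension of $\F$. A \emph{$\phi$-module} over $\F'$ is a tuple $M=(M_i)_{i\in\Z/n}$ of $d$-dimensional $\F'((u))$-vector spaces with maps $\phi\colon M_{i-1}\to M_i$. These maps are semilinear for $f(u)\mapsto f(u^p)$, and their images span. By Fontaine's equivalence, $\phi$-modules correspond to $d$-dimensional representations of $G_{K_\infty}$. As in \cite{Kis}, the $\phi$-module of $V_{\F}$ is the one attached to $V_{\F}(-1)|_{G_{K_\infty}}$ by the covariant equivalence.

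A \emph{lattice} in $M$ is a tuple $L=(L_i)$ of $\F'[[u]]$-lattices. We let $\phi^*L$ be the lattice whose $i$-th component is spanned by $\phi(L_{i-1})$. We write $\pos(L,L')=\lambda$ if each $L_i$ has a basis $(v_a)$ such that $(u^{\lambda_{i,a}}v_a)$ is a basis of $L'_i$. The lattices in position $\lambda$ to a fixed one form a smooth irreducible variety $\Gr_\lambda$ of dimension $D_\lambda$.

For effective $\mu$, put
\[
 C_\mu(M)=\{L\mid \pos(L,\phi^*L)\leq\mu\},\qquad
 C^\circ_\mu(M)=\{L\mid \pos(L,\phi^*L)=\mu\}.
\]
If $M$ is the $\phi$-module of $V_{\F}$, then $\GR_{V_{\F},0}$ is the variety of lattices with $u^eL\subset\phi^*L\subset L$ \cite[Corollary 2.1.13]{Kis}. So it is the disjoint union of the $C_\mu(M)$ for which every $\mu_i$ has the form $(e,\dots,e,r_i,0,\dots,0)$ with $0\leq r_i\leq e$.

Put $G=GL_d(\F'((u)))^n$ and $\phi(g)_i=g_{i-1}(u^p)$. Let $\Gamma_0\subset G$ be the stabilizer of the standard lattice $\Lambda$, and $\Gamma_N$ its congruence subgroup of level $u^N$. After a choice of basis, a $\phi$-module is given by an operator $b\phi$ with $b\in G$. A change of basis replaces $b$ by $g^{-1}b\phi(g)$. We call this action \emph{twisted conjugation}.

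\begin{lem}\label{lem:twist}
Let $S\subset G$ be a finite union of double cosets of $\Gamma_0$. For all large $N$, the group $\Gamma_N$ acts freely on $S$ by twisted conjugation, and the orbit of $b$ is $\Gamma_Nb$.
\end{lem}

\begin{proof}
This is \cite[Proposition 2.2]{PR2}. For $m\geq N\gg0$ and $b\in S$ we have $b\phi(\Gamma_m)b^{-1}\subset\Gamma_{m+1}$. By successive approximation, $g\mapsto g^{-1}b\phi(g)b^{-1}$ is then a bijection of $\Gamma_N$.
\end{proof}

Let $\cC_\mu$ be the stack over $\F$ of pairs $(M,L)$ with $L\in C_\mu(M)$. Let $\mathcal{R}$ be the stack of $\phi$-modules.

\begin{prop}\label{prop:stack}
\begin{enumerate}
\item The stack $\cC_\mu$ is the quotient, by the connected linear algebraic group $\Gamma_0/\Gamma_N$, of a $\Gamma_0/\Gamma_N$-torsor over a Schubert variety of dimension $D_\mu$. It is irreducible of dimension $D_\mu$. For $\nu\leq\mu$, the stratum $\cC_\nu^\circ$ on which $\pos(L,\phi^*L)=\nu$ is smooth of dimension $D_\nu$.
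\item The morphism $\cC_\mu\to\mathcal{R}$ is representable and proper. Its image $\cZ_\mu$ is a closed substack of $\mathcal{R}$, and is an algebraic stack of finite type.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) follows from Lemma \ref{lem:twist}; see \cite[Section 2]{PR2}. The torsor is $\Gamma_N\backslash\{b\mid\pos(\Lambda,b\Lambda)\leq\mu\}$, mapped to the affine Grassmannian by $b\mapsto b^{-1}\Lambda$. For (2), see \cite[Section 2]{PR2} and \cite[Sections 1.2 and 5.4]{EG}.
\end{proof}

Put $\cK_\mu=\IC(\cC_\mu)[-D_\mu]$. We use the same symbol for its restriction to a fiber $C_\mu(M)$. By (1) above, its stalks are those of the intersection complex of a Schubert variety. By \cite{Lus}, the trace of Frobenius at a point of $\cC^\circ_\nu$ over a finite field $\F'$ is therefore $k_{\mu\nu}(|\F'|)$, where
\[
 k_{\mu\nu}(t)=t^{(D_\mu-D_\nu)/2}\prod_iK_{\mu_i\nu_i}(t^{-1})\in\Z[t]
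\]
and the $K_{\mu_i\nu_i}$ are Kostka--Foulkes polynomials. We have $k_{\mu\mu}=1$. If $d=2$, then $\cK_\mu$ is the constant sheaf.

Now let $h\geq1$, and let $\bd=(d_{i,j})$, for $i\in\Z/n$ and $1\leq j\leq h$, be a tuple of integers in $[0,d]$. Let $Y_{\bd}(M)$ be the projective variety of chains of lattices
\[
 L^{(0)}\supset L^{(1)}\supset\dots\supset L^{(h)}=\phi^*L^{(0)},\qquad
 uL^{(j-1)}\subset L^{(j)},\quad \dim L_i^{(j-1)}/L_i^{(j)}=d_{i,j}.
\]
Define $D_{\bd}$, $W_{\bd}$ and $N_{\mu\bd}$ as in the introduction. Let $\mu(\bd)_i$ be the partition conjugate to the decreasing rearrangement of $(d_{i,1},\dots,d_{i,h})$. Then $D_{\mu(\bd)}=D_{\bd}$ and $N_{\mu(\bd)\bd}=1$. Every effective $\mu$ has the form $\mu(\bd)$.

\begin{prop}\label{prop:satake}
For every $\phi$-module $M$,
\[
 H^m(Y_{\bd}(M))\cong\bigoplus_{\nu\leq\mu(\bd)}
 H^{m-D_{\bd}+D_\nu}(C_\nu(M),\cK_\nu)^{\oplus N_{\nu\bd}}.
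\]
If $M$ is defined over $\F$, the inclusion of the summand $\nu=\mu(\bd)$ commutes with Frobenius.
\end{prop}

\begin{proof}
Consider the forgetful morphism $f$ from the stack of all chains to $\cC_{\mu(\bd)}$. Over the torsor of Proposition \ref{prop:stack}, it is a base change of the convolution morphism for minuscule Schubert varieties. The geometric Satake equivalence \cite{MV} gives
\[
 Rf_*\Ql[D_{\bd}]\cong\bigoplus_\nu\IC(\cC_\nu)^{\oplus N_{\nu\bd}}.
\]
The summand with full support is canonical, and hence defined over $\F$. Now apply proper base change.
\end{proof}

We also need an elementary lemma.

\begin{lem}\label{lem:graded}
Let $A=\F[x_1,\dots,x_N]$ be graded so that the $x_i$ are homogeneous of positive weight. Let $g_1,\dots,g_r\in A$, and write $g_i=\hat g_i+(\text{terms of lower weight})$ with $\hat g_i$ homogeneous. If the differentials of the $\hat g_i$ at the origin are linearly independent, then $A/(g_1,\dots,g_r)$ is a polynomial ring in $N-r$ variables.
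\end{lem}

\begin{proof}
Choose $N-r$ of the variables which, together with the $\hat g_i$, give a basis of the cotangent space at the origin. By the graded Nakayama lemma these $N$ elements generate $A$. By induction on the weight, they still do so when each $\hat g_i$ is replaced by $g_i$. Any $N$ generators of $A$ are algebraically independent.
\end{proof}

\section{The case where $V_{\F}$ is semisimple}\label{sec:ss}

A semisimple representation of $G_K$ over $\F$ is tamely ramified, and $G_{K_\infty}$ surjects onto the tame quotient of $G_K$. So its $\phi$-module is semisimple. In this section $M$ is any semisimple $\phi$-module.

\begin{lem}\label{lem:normal}
After enlarging $\F$, there are a finite set $\Omega=\coprod_{i\in\Z/n}\Omega_i$, a permutation $w$ of $\Omega$ with $w\Omega_i=\Omega_{i+1}$, numbers $x_a\in\mathbb{Q}\cap[0,1)$ and $c_a\in\F^\times$ for $a\in\Omega$, and bases $(e_a)_{a\in\Omega_i}$ of the $M_i$ such that
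\[
 px_a-x_{wa}\in\Z,\qquad \phi(e_a)=c_a\,u^{px_a-x_{wa}}\,e_{wa}.
\]
Call $(i,x_a)$ the \emph{label} of $a\in\Omega_i$. We may also arrange the following.
\begin{enumerate}
\item The elements of one cycle of $w$ have distinct labels.
\item If two cycles share a label, they have the same set of labels. Then either the products of the $c_a$ over the two cycles differ, or elements with equal labels have equal $c_a$. In the latter case we call the cycles \emph{copies} of each other.
\end{enumerate}
\end{lem}

\begin{proof}
An irreducible representation of $G_{K_\infty}$ over $\overline{\F}$ is induced from a character of an unramified extension, of degree $r/n$ say. So its $\phi$-module has a basis $(e_a)_{a\in\Z/r}$ with $\phi(e_a)=c_au^{m_a}e_{a+1}$. Define $x_a$ by $px_a-x_{a+1}=m_a$. After multiplying the $e_a$ by powers of $u$, we have $0\leq x_a<1$.

The label of $a$ determines that of $a+1$. If a label were repeated, the labels would have a period $r'<r$. Then $\phi^{r'}$ would act on $e_0,e_{r'},e_{2r'},\dots$ by a power of $u$ times a constant matrix. An eigenvector of this matrix would generate a proper submodule. This proves (1). For (2), multiplying the $e_a$ by constants changes the $c_a$ arbitrarily, subject only to fixing their product over each cycle.
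\end{proof}

Define $\sigma\colon\mathbb{Q}^\Omega\to\mathbb{Q}^\Omega$ by $(\sigma y)_{wa}=py_a$. The map $\sigma-1$ is bijective. Regard $\Z^\Omega$ as the character group of the diagonal torus of $GL_d^n=\prod_iGL(\Ql^{\Omega_i})$, and put
\[
 \mathbb{T}=\{\zeta\in(\Ql^\times)^\Omega\mid \zeta_a=\zeta_{wa}^{\,p}\text{ for all }a\}.
\]
This group is a product of one copy of $\F_{p^r}^\times$ for each cycle of length $r$, so it is a maximal torus of $GL_d(k)$. Its character group is $\Z^\Omega/(\sigma-1)\Z^\Omega$. We let $\theta$ be the class of $(\sigma-1)x$.

Number the cycles so that copies of each other are consecutive, and let $\kappa(a)$ be the number of the cycle of $a$. We write
\[
 (y,a)\prec(y',b)\quad\text{if } y<y', \text{ or if } y=y'\text{ and }\kappa(a)<\kappa(b).
\]
Let $s$ run over the classes of copies, and let $n_s$ be the number of cycles in the class $s$. Choose elements $a_{s,1},\dots,a_{s,n_s}$ with a common label, one in each cycle of the class, listed so that $\kappa$ increases.

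\begin{defn}\label{def:P}
Let $\ep=(\ep_{a,j})$, for $a\in\Omega$ and $1\leq j\leq h$, be an array of zeros and ones with $\sum_{a\in\Omega_i}\ep_{a,j}=d_{i,j}$. There are unique $y^{(0)},\dots,y^{(h)}\in\mathbb{Q}^\Omega$ with
\[
 y^{(j)}_a=y^{(j-1)}_a+\ep_{a,j},\qquad y^{(h)}=\sigma y^{(0)}.
\]
We call $\ep$ \emph{admissible} if $y^{(0)}\in x+\Z^\Omega$. An admissible $\ep$ is \emph{dominant} if for every $s$ the sequence
\begin{equation}\label{eq:base}
 y^{(0)}_{a_{s,1}},\ \dots,\ y^{(0)}_{a_{s,n_s}}
\end{equation}
is nonincreasing. Let $[\ep]_t$ be the product over $s$ of the Gaussian multinomial coefficients, in the variable $t$, attached to the multiplicities of the values in \eqref{eq:base}. Let $\inv(\ep)$ be the number of triples $(j,a,b)$, with $a$ and $b$ in the same $\Omega_i$, such that
\[
 \ep_{a,j}=1,\qquad \ep_{b,j}=0,\qquad (y^{(j)}_a,a)\prec(y^{(j)}_b,b).
\]
We put
\[
 P_{\bd}(t)=\sum_{\ep\ \mathrm{dominant}}[\ep]_t\;t^{\inv(\ep)}.
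\]
\end{defn}

If $M$ is multiplicity free, then every admissible array is dominant and $[\ep]_t=1$.

Call a decomposition of a variety into locally closed subsets \emph{filtrable} if the subsets can be ordered so that all initial unions are closed. An \emph{affine paving} is a filtrable decomposition into affine spaces over $\F$.

\begin{prop}\label{prop:paving}
The variety $Y_{\bd}(M)$ has an affine paving in which the number of cells of dimension $m$ is the coefficient $b_m$ of $t^m$ in $P_{\bd}(t)$. Its cohomology vanishes in odd degrees, and $H^{2m}(Y_{\bd}(M),\Z_\ell)\cong\Z_\ell(-m)^{b_m}$. Moreover $P_{\bd}(1)=\dim W_{\bd}^\theta$.
\end{prop}

\begin{proof}
We begin with coordinates on Schubert cells. For $y\in x_a+\Z$, call $e_{a,y}=u^{y-x_a}e_a$ a \emph{monomial} of degree $y$. Then
\[
 \phi(e_{a,y})=c_a\,e_{wa,\,py}.
\]
By Lemma \ref{lem:normal}(1), the relation $\prec$ is a total order on the monomials of each $M_i$. It is preserved by $\phi$ and by $u$. The \emph{leading monomial} of a nonzero vector is the least monomial occurring in it.

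For a lattice $L$, let $y_a(L)$ be the least $y$ such that $e_{a,y}$ is the leading monomial of an element of $L$. For $y\in x+\Z^\Omega$, put $O(y)=\{L\mid y(L)=y\}$. These are Schubert cells in the affine Grassmannian, so they induce a filtrable decomposition of any projective subvariety.

A \emph{root} is a triple $\alpha=(a,b,\delta)$ with $a\neq b$ in the same $\Omega_i$ and $\delta\in x_b-x_a+\Z$. We call $\delta$ its degree. The root is \emph{positive} if $(0,a)\prec(\delta,b)$. Put
\[
 \Phi(y)=\{(a,b,\delta)\text{ positive}\mid \delta<y_b-y_a\}.
\]
Every $L\in O(y)$ has a unique basis of the form
\begin{equation}\label{eq:basis}
 f_a=e_{a,y_a}+\sum_{\alpha=(a,b,\delta)\in\Phi(y)}z_\alpha(L)\,e_{b,\,y_a+\delta},
\end{equation}
and the $z_\alpha$ identify $O(y)$ with $\mathbb{A}^{\Phi(y)}$.

For $\alpha=(a,b,\delta)$, put $\sigma\alpha=(wa,wb,p\delta)$ and $c_\alpha=c_b/c_a$. Then $\alpha\in\Phi(y)$ if and only if $\sigma\alpha\in\Phi(\sigma y)$. The vectors $c_a^{-1}\phi(f_a)$ again have the form \eqref{eq:basis}. Hence $\phi^*L\in O(\sigma y)$, and
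\begin{equation}\label{eq:linear}
 z_{\sigma\alpha}(\phi^*L)=c_\alpha z_\alpha(L)\quad(\alpha\in\Phi(y)),
 \qquad z_\beta(\phi^*L)=0\quad(\beta\notin\sigma\Phi(y)).
\end{equation}

A point of $Y_{\bd}(M)$ therefore determines an admissible array $\ep$, by the rule $y^{(j)}=y(L^{(j)})$. Let $Z(\ep)$ be the locus of points with a given array. These loci form a filtrable decomposition of $Y_{\bd}(M)$.

\begin{lem}\label{lem:cell}
If $\ep$ is dominant, then $Z(\ep)\cong\mathbb{A}_{\F}^{\inv(\ep)}$.
\end{lem}

\begin{proof}
Let $A(\ep)$ be the variety of chains with $uL^{(j-1)}\subset L^{(j)}\subset L^{(j-1)}$ and $L^{(j)}\in O(y^{(j)})$. We do not yet require $L^{(h)}=\phi^*L^{(0)}$.

Suppose $L^{(j-1)}$ is given, with basis $(f_a)$ as in \eqref{eq:basis}. Then $L^{(j)}$ is spanned by the $uf_a$ with $\ep_{a,j}=1$, together with vectors
\[
 f_b+\sum_a s_{j,b,a}\,f_a\qquad(\ep_{b,j}=0).
\]
The sum is over those $a$ in the same $\Omega_i$ as $b$ with $\ep_{a,j}=1$ and $(y_b^{(j-1)},b)\prec(y_a^{(j-1)},a)$. The coefficients are unique and arbitrary. So $A(\ep)$ is an affine space, with coordinates $z_\alpha(L^{(0)})$ and $s_{j,b,a}$. Its origin is the chain of lattices spanned by monomials.

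Choose a positive integer $B$, so large and so divisible that $\omega(e_{a,y})=By+\kappa(a)$ is integral and strictly increasing for $\prec$ on each $M_i$. Let $\mathbb{G}_m$ act on each monomial with weight $\omega$. This action rescales $u$, so it acts on lattices, and it preserves $O(y)$ and $A(\ep)$. The coordinates on $A(\ep)$ are homogeneous of positive weight. For $\beta=(a,b,\delta)$, the function $z_\beta$ has weight $B\delta+\kappa(b)-\kappa(a)$.

The locus $Z(\ep)$ is cut out of $A(\ep)$ by the functions
\[
 g_\beta=z_\beta(L^{(h)})-z_\beta(\phi^*L^{(0)}),\qquad\beta\in\Phi(y^{(h)}).
\]
If $\beta$ has positive degree, then by \eqref{eq:linear} the second term is zero or has lower weight than the first. In that case put $\hat g_\beta=z_\beta(L^{(h)})$. If $\beta$ has degree zero, then $g_\beta$ is homogeneous, and we put $\hat g_\beta=g_\beta$.

We claim that the differentials $d\hat g_\beta$ at the origin are linearly independent. For a positive root $\gamma=(a,b,\delta)$, let $E_\gamma$ be the $\F((u))$-linear map which sends $e_{a,y}$ to $e_{b,y+\delta}$ and kills the other basis vectors. The automorphisms $1+vE_\gamma$ preserve leading monomials, so they act on $A(\ep)$. They move the origin of $O(y)$ along the $z_\gamma$-axis if $\gamma\in\Phi(y)$, and fix it otherwise. Let $\xi_\gamma$ be the resulting tangent vector at the origin of $A(\ep)$.

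Suppose that $\sum\lambda_\beta\,d\hat g_\beta=0$, and put $\lambda_\beta=0$ for $\beta\notin\Phi(y^{(h)})$. Evaluating on $\xi_\gamma$ and using \eqref{eq:linear}, we get
\[
 \lambda_\gamma=0\ \text{ if $\gamma$ has positive degree},\qquad
 \lambda_\gamma=c_\gamma\lambda_{\sigma\gamma}\ \text{ if $\gamma$ has degree zero}.
\]
Let $\gamma=(a,b,0)$ be positive. Then $a$ and $b$ have the same label, so they lie in distinct cycles of the same length. The product of the $c_{\gamma'}$ over the $\sigma$-orbit of $\gamma$ is the ratio of the two products in Lemma \ref{lem:normal}(2). If this ratio is not $1$, then $\lambda$ vanishes on the orbit.

Otherwise the two cycles are copies, and the orbit contains a root $\gamma'=(a_{s,r},a_{s,r'},0)$ with $r<r'$. Dominance says that $\gamma'\notin\Phi(y^{(0)})$. Hence $\sigma\gamma'\notin\Phi(y^{(h)})$, so $\lambda_{\sigma\gamma'}=0$. Again $\lambda$ vanishes on the orbit. This proves the claim.

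By Lemma \ref{lem:graded}, $Z(\ep)$ is an affine space of dimension $\dim A(\ep)-|\Phi(y^{(h)})|$. To compute this number, fix a very small real number $\eta>0$. For $a\neq b$ in the same $\Omega_i$, put
\[
 v_{ab}(y)=y_a-y_b+\eta\,(\kappa(a)-\kappa(b)).
\]
This is never an integer. The unordered pair $\{a,b\}$ contributes the integer part of $|v_{ab}(y)|$ to $|\Phi(y)|$.

At step $j$ this contribution can change only if $\ep_{a,j}\neq\ep_{b,j}$. Say $\ep_{a,j}=1$ and $\ep_{b,j}=0$. Then $v=v_{ab}(y^{(j-1)})$ is replaced by $v+1$, and there are three cases.
\begin{itemize}
\item If $v>0$, the contribution increases by one. These are exactly the triples for which there is a coordinate $s_{j,b,a}$.
\item If $-1<v<0$, the contribution does not change.
\item If $v<-1$, the contribution decreases by one. These are exactly the triples counted by $\inv(\ep)$.
\end{itemize}
Hence $|\Phi(y^{(h)})|=\dim A(\ep)-\inv(\ep)$.
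\end{proof}

We now deal with the remaining arrays by symmetry. The group $H=\prod_sGL_{n_s}$ acts on $M$ by mixing the copies. It commutes with $\phi$, so it acts on $Y_{\bd}(M)$.

A \emph{block} is the set of all monomials of a given degree in a given $M_i$ whose cycles lie in a given class $s$. Blocks are intervals for $\prec$. For a block $\mathcal{B}$, let $\gr_{\mathcal{B}}L$ be the space of $\mathcal{B}$-components of those elements of $L$ that involve no monomial preceding $\mathcal{B}$. This construction is $H$-equivariant.

Decompose $Y_{\bd}(M)$ into $H$-stable subsets $Y'$ according to the dimensions of all the $\gr_{\mathcal{B}}L^{(0)}$. This decomposition is filtrable, because it is induced by Schubert cells relative to a partial flag. For each $s$, the blocks $\{e_{a_{s,1},y},\dots,e_{a_{s,n_s},y}\}$ are identified with one another by powers of $u$. As $y$ grows, the corresponding spaces $\gr_{\mathcal{B}}L^{(0)}$ form an increasing filtration of an $n_s$-dimensional space. We obtain an $H$-equivariant morphism from $Y'$ to a partial flag variety of $H$.

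The leading monomials of $\gr_{\mathcal{B}}L$ are the leading monomials of $L$ which lie in $\mathcal{B}$. So a point of $Y'$ maps to the flag spanned by final segments of the standard bases if and only if its array is dominant. The fiber over this flag is therefore the union of the $Z(\ep)\subset Y'$ with $\ep$ dominant, and Lemma \ref{lem:cell} paves it. By equivariance, the inverse image of each Bruhat cell is the product of that cell with this fiber. The Bruhat cells are counted by $[\ep]_t$. This gives the required paving.

The cohomology of a projective variety with an affine paving is free and even. It is dual to the group spanned by the classes of the closures of the cells. This gives the second assertion.

Finally, the group $\prod_s\mathfrak{S}_{n_s}$ permutes the admissible arrays and rearranges the sequences \eqref{eq:base}. So $P_{\bd}(1)$ is the number of all admissible arrays. The arrays index a weight basis of $W_{\bd}$, and the weight of $\ep$ is
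\[
 y^{(h)}-y^{(0)}=(\sigma-1)y^{(0)}.
\]
This weight restricts to $\theta$ on $\mathbb{T}$ if and only if $y^{(0)}-x\in\Z^\Omega$. Thus $P_{\bd}(1)=\dim W_{\bd}^\theta$.
\end{proof}

Let $\mu$ be effective with entries at most $h$, and let $\mu'_i$ be the conjugate partition of $\mu_i$. For $\tau=(\tau_i)\in\mathfrak{S}_h^n$, put $\bd(\tau)_{i,j}=\mu'_{i,j}-j+\tau_i(j)$. We define
\begin{equation}\label{eq:Q}
 Q_\mu(t)=\sum_{\tau}\sgn(\tau)\;t^{(D_\mu-D_{\bd(\tau)})/2}\,P_{\bd(\tau)}(t),
\end{equation}
omitting the terms in which $\bd(\tau)$ has an entry outside $[0,d]$. Let $c_\nu(t)$ be the solution of the unitriangular system
\[
 \sum_{\nu\leq\mu}k_{\mu\nu}(t)\,c_\nu(t)=Q_\mu(t)\qquad(\mu\text{ effective}).
\]

\begin{prop}\label{prop:IC}
\begin{enumerate}
\item The space $H^m(C_\mu(M),\cK_\mu)$ vanishes for odd $m$. Geometric Frobenius acts on $H^{2m}(C_\mu(M),\cK_\mu)$ by $|\F|^m$. We have
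\[
 \sum_m\dim H^{2m}(C_\mu(M),\cK_\mu)\,t^m=Q_\mu(t),\qquad Q_\mu(1)=\dim W_\mu^\theta.
\]
\item For every finite extension $\F'$ of $\F$, we have $|C_\nu^\circ(M)(\F')|=c_\nu(|\F'|)$.
\item If $M$ is the $\phi$-module of $V_{\F}$, then the zeta function of $\GR_{V_{\F},0}$ is $\prod_i(1-|\F|^iT)^{-m_i}$, where
\begin{equation}\label{eq:zeta}
 \sum_im_it^i=\sum_{\nu}c_\nu(t)
\end{equation}
and $\nu$ runs over the coweights with entries in $[0,e]$. If $d=2$, then $m_i=\dim H^{2i}(\GR_{V_{\F},0})$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $\bd$ with $\mu(\bd)=\mu$. The first two assertions of (1) follow from Propositions \ref{prop:satake} and \ref{prop:paving}.

Let $\tilde Q_\mu(t)$ be the Poincar\'e polynomial in (1). Consider the additive function $\chi$ on polynomial representations of $GL_d^n$ with $\chi(W_\mu)=t^{-D_\mu/2}\tilde Q_\mu(t)$. The same two propositions give
\[
 \chi(W_{\bd})=t^{-D_{\bd}/2}P_{\bd}(t)\qquad\text{for all }\bd.
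\]
The dual Jacobi--Trudi identity \cite[I.3.5]{Mac} says that $W_\mu=\sum_\tau\sgn(\tau)W_{\bd(\tau)}$ as virtual representations. Hence $\tilde Q_\mu=Q_\mu$. At $t=1$, the function $\chi$ agrees with $W\mapsto\dim W^\theta$ on every $W_{\bd}$, and therefore on $W_\mu$. This proves (1).

By (1), the trace formula for $\cK_\mu$ on $C_\mu(M)$ reads
\[
 \sum_{\nu\leq\mu}k_{\mu\nu}(|\F'|)\,|C^\circ_\nu(M)(\F')|=Q_\mu(|\F'|).
\]
This gives (2), and then \eqref{eq:zeta}. If $d=2$, then $\cK_\mu$ is constant, so (1) describes the ordinary cohomology of $C_\mu(M)$.
\end{proof}

\begin{rem}
Take $p=3$, $n=1$, $h=e=4$ and $d=2$. Let $V_{\F}(-1)$ be trivial, and let all $d_{i,j}=1$. There are six dominant arrays with $y^{(0)}=(1,1)$, and their values of $\inv$ are $0,1,1,1,2,2$. There is one with $y^{(0)}=(2,0)$. It has $\inv(\ep)=0$ and $[\ep]_t=1+t$. So $P_{\bd}(t)=2+4t+2t^2$. The total $8$ is the dimension of the invariants of $\mathbb{T}=\{\pm1\}^2$ in $(\mathrm{std})^{\otimes4}$.
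\end{rem}

\section{The case where $V_{\F}$ is arbitrary}\label{sec:gen}

For a general $\phi$-module there is no normal form like that of Lemma \ref{lem:normal}. We instead count pairs of lattices in all $\phi$-modules at once.

\begin{prop}\label{prop:pairs}
Let $\nu$ and $\nu'$ be effective, with $|\nu_i|=|\nu'_i|$ for all $i$. The locus of triples $(M,L,L')$ in $\cC_\nu^\circ\times_{\mathcal{R}}\cC^\circ_{\nu'}$ with $L\neq L'$ has dimension at most
\[
 \frac{D_\nu+D_{\nu'}}{2}-(p-1)(d-1).
\]
\end{prop}

\begin{proof}
The fiber product is of finite type. So it is a finite union of locally closed substacks $\mathcal{P}_\lambda$, on which $\pos(L,L')=\lambda$. Put $(\phi\lambda)_i=p\lambda_{i-1}$. Then $\pos(\phi^*L,\phi^*L')=\phi\lambda$ and $D_{\phi\lambda}=pD_\lambda$.

Suppose that $\mathcal{P}_\lambda$ is nonempty and $\lambda\neq0$. Comparing indices of lattices gives
\[
 |\nu_i|+p|\lambda_{i-1}|=|\lambda_i|+|\nu'_i|,
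\]
so $|\lambda_i|=0$ for all $i$. Some $\lambda_i$ therefore has $\lambda_{i,1}\geq1$ and $\lambda_{i,d}\leq-1$. It follows that $D_\lambda\geq2(d-1)$. So it suffices to prove
\begin{equation}\label{eq:dim}
 \dim\mathcal{P}_\lambda\leq\frac{D_\nu+D_{\nu'}}{2}-\frac{p-1}{2}\,D_\lambda .
\end{equation}

Let $\F'$ be a finite extension of $\F$. We compute the mass of $\mathcal{P}_\lambda(\F')$, that is, the sum of $1/|\mathrm{Aut}|$ over its isomorphism classes. Give the unimodular group $G$ the Haar measure with $\vol(\Gamma_0)=1$. The stabilizer $\Gamma(\lambda)$ of the pair $(\Lambda,u^\lambda\Lambda)$ has volume $|\Gr_\lambda(\F')|^{-1}$.

By the elementary divisor theorem, $\mathcal{P}_\lambda(\F')$ is the quotient groupoid of the compact open set
\[
 S=\{b\in G\mid \pos(\Lambda,b\Lambda)=\nu,\ \pos(u^\lambda\Lambda,\,bu^{\phi\lambda}\Lambda)=\nu'\}
\]
by twisted conjugation under $\Gamma(\lambda)$. For large $N$, the group $\Gamma_N$ is normal in $\Gamma(\lambda)$. By Lemma \ref{lem:twist}, it acts freely on $S$ with orbits of volume $\vol(\Gamma_N)$. So the mass is $\vol(S)/\vol(\Gamma(\lambda))$.

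The map $b\mapsto(b\Lambda,\,bu^{\phi\lambda}\Lambda)$ sends $S$ onto the set of pairs $(J,J')$ of lattices with
\[
 \pos(\Lambda,J)=\nu,\qquad\pos(u^\lambda\Lambda,J')=\nu',\qquad\pos(J,J')=\phi\lambda .
\]
Its fibers are cosets of $\Gamma(\phi\lambda)$. Dividing by $\vol(\Gamma(\lambda))$ amounts to letting $u^\lambda\Lambda$ vary over $\Gr_\lambda(\F')$. Hence the mass is
\[
 \frac{|\Pi(\F')|}{|\Gr_{\phi\lambda}(\F')|},
\]
where $\Pi$ is the variety of triples $(L',J',J)$ of lattices with
\[
 \pos(\Lambda,L')=\lambda,\quad \pos(L',J')=\nu',\quad \pos(J,J')=\phi\lambda,\quad \pos(\Lambda,J)=\nu .
\]

The variety $\Pi$ consists of closed quadrilaterals starting at $\Lambda$. So it is the fiber over the base point of a fourfold convolution morphism. Convolution is semismall \cite[Lemma 4.4]{MV}, and therefore
\[
 \dim\Pi\leq\tfrac12\,(D_\lambda+D_{\nu'}+pD_\lambda+D_\nu).
\]
Since $\dim\Gr_{\phi\lambda}=pD_\lambda$, the mass is $O(|\F'|^{m})$ as $\F'$ varies, where $m$ is the right side of \eqref{eq:dim}.

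The stack $\mathcal{P}_\lambda$ is representable over $\cC_\nu$. By Proposition \ref{prop:stack}, it is the quotient of an algebraic space of finite type by a connected linear algebraic group. By Lang's theorem, its mass is the ratio of the numbers of points of the space and of the group. The Lang--Weil estimate now gives \eqref{eq:dim}.
\end{proof}

\begin{prop}\label{prop:small}
The stack $\cZ_\mu$ has dimension $D_\mu$. For $\delta\geq0$, the locus where $C_\mu(M)$ has at least two points and dimension at least $\delta$ has codimension at least $2\delta+(p-1)(d-1)$. Moreover,
\[
 R\Theta_{\mu*}\IC(\cC_\mu)\cong\IC(\cZ_\mu).
\]
\end{prop}

\begin{proof}
If $d=1$, the index computation above shows that every fiber has at most one point, and the proposition follows. So let $d\geq2$.

By Proposition \ref{prop:pairs}, the locus $L\neq L'$ in $\cC_\mu\times_{\mathcal{R}}\cC_\mu$ has dimension at most $D_\mu-(p-1)(d-1)$. Its projection to $\cC_\mu$ is representable, so the image is not dense. Thus $\Theta_\mu$ is generically injective, and $\dim\cZ_\mu=D_\mu$. If $C_\mu(M)$ has at least two points and dimension at least $\delta$, then the fiber of the locus $L\neq L'$ over $M$ has dimension at least $2\delta$. This proves the codimension bound.

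For $\nu\leq\mu$ and $\delta\geq0$, let $\cZ_{\nu,\delta}\subset\cZ_\mu$ be the constructible set on which $\dim C^\circ_\nu(M)=\delta$. We have
\begin{equation}\label{eq:strata}
 \dim\cZ_{\nu,0}\leq D_\nu,\qquad \dim\cZ_{\nu,\delta}<D_\nu-2\delta\quad(\delta>0).
\end{equation}
The first inequality holds because $\dim\cC_\nu^\circ=D_\nu$. The second is Proposition \ref{prop:pairs} with $\nu'=\nu$.

Put $\mathcal{F}=R\Theta_{\mu*}\IC(\cC_\mu)$. It is self-dual, since $\Theta_\mu$ is proper and representable. Choose a smooth dense open substack $U\subset\cZ_\mu$ over which each geometric fiber is a single point lying in $\cC_\mu^\circ$. Over $U$, the morphism $\Theta_\mu$ is a universal homeomorphism. So $\mathcal{F}|_U=\Ql[D_\mu]$. By the characterization of the intermediate extension, it remains to show for every $m$ that
\begin{equation}\label{eq:support}
 \dim\bigl(\operatorname{supp}\mathcal{H}^m(\mathcal{F})\smallsetminus U\bigr)<-m .
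\end{equation}

This is clear for $m\leq-D_\mu$. Let $m>-D_\mu$, and suppose that $\mathcal{H}^m(\mathcal{F})_M\neq0$. The restriction of $\IC(\cC_\mu)$ to $\cC_\nu^\circ$ lies in degrees at most $-D_\nu$, and in degrees less than $-D_\nu$ if $\nu\neq\mu$. Stratifying $C_\mu(M)$, we find $\nu$ and $\delta$ such that $M\in\cZ_{\nu,\delta}$ and
\[
 m\leq2\delta-D_\nu,
\]
with strict inequality if $\nu\neq\mu$. The pair $(\nu,\delta)$ cannot be $(\mu,0)$, because $m>-D_\mu$. In every other case \eqref{eq:strata} gives $\dim\cZ_{\nu,\delta}<-m$. This proves \eqref{eq:support}.
\end{proof}

\begin{rem}\label{rem:sharp}
Let $d=2$, $n=1$ and $\mu=(p-1,0)$, so that $D_\mu=p-1$. Let $M$ be given by $\phi(e_a)=c_ae_a$ with $c_1\neq c_2$. Then $C_\mu(M)$ contains the two lattices $\langle ue_1,e_2\rangle$ and $\langle e_1,ue_2\rangle$. Such $\phi$-modules depend on two parameters and have two-dimensional automorphism groups. So they form a locus of codimension exactly $p-1$ in $\cZ_\mu$.
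\end{rem}

\section{Deformation rings}\label{sec:def}

Let $E$ be a finite extension of $\mathbb{Q}_p$ containing the images of all embeddings of $K$. Let $\cO$ be its ring of integers, and assume that the residue field is $\F$. Let $\psi_{i,1},\dots,\psi_{i,e}$ be the embeddings $K\to E$ which induce the $i$-th embedding of $k$, and put $\pi_{i,j}=\psi_{i,j}(\pi)$. In this section $h=e$, and $M$ is the $\phi$-module of $V_{\F}$.

Let $R$ be the universal framed flat deformation $\cO$-algebra of $V_{\F}$. Let $\Spec R_{\bd}[1/p]$ be the open and closed subscheme of $\Spec R[1/p]$ on which the Hodge--Tate weight $0$ has multiplicity $d_{i,j}$ at $\psi_{i,j}$. The remaining weights are $1$, the weight of the cyclotomic character. We put
\[
 X_{\bd}=\Spec\bigl(R_{\bd}[1/p]\otimes_E\overline{E}\bigr).
\]

Let $A$ be a finite local $\cO$-algebra killed by a power of $p$. A \emph{Kisin module} over $A$ is a free $(W(k)\otimes A)[[u]]$-module $\fM$ of rank $d$ with an injection $\phi^*\fM\to\fM$ whose cokernel is killed by $E_\pi(u)$. We use the following results of Kisin \cite[Sections 1.2, 2.1 and Proposition 2.4.8]{Kis}.
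\begin{enumerate}
\item[(K1)] A Kisin module over $A$ gives a flat representation of $G_K$ on a free $A$-module, compatibly with base change. The $A$-module $\fM/\phi^*\fM$ is free.
\item[(K2)] There is a projective $R$-scheme $\GR$ whose $A$-points are the pairs consisting of a framed flat deformation $V_A$ and a Kisin module $\fM$ which is a lattice in the $\phi$-module of $V_A$. The representation attached to $\fM$ by (K1) is $V_A$.
\item[(K3)] The morphism $\GR[1/p]\to\Spec R[1/p]$ is an isomorphism. On it, the rank of the $\psi_{i,j}$-eigenspace of $\fM/\phi^*\fM$ is the multiplicity of the weight $0$ at $\psi_{i,j}$.
\end{enumerate}

\begin{prop}\label{prop:def}
For all $r\geq1$, there is a Galois-equivariant isomorphism
\[
 H^*(X_{\bd},\Z/\ell^r)\cong H^*(Y_{\bd}(M),\Z/\ell^r).
\]
\end{prop}

\begin{proof}
Write $\fM=\bigoplus_i\fM_i$. Let $\cY\to\GR$ classify the chains of $u$-stable submodules
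\[
 \fM_i=\fM_i^{(0)}\supset\fM_i^{(1)}\supset\dots\supset\fM_i^{(e)}=(\phi^*\fM)_i
\]
in which $\fM_i^{(j-1)}/\fM_i^{(j)}$ is locally free of rank $d_{i,j}$ and killed by $u-\pi_{i,j}$. These are flags in the vector bundle $\fM/\phi^*\fM$. By formal GAGA, this bundle and its $u$-action are defined on the scheme $\GR$. So $\cY$ is projective over $R$.

The closed fiber of $\cY$ is $Y_{\bd}(M)$, up to nilpotents. After inverting $p$, the $\pi_{i,j}$ are distinct for each $i$. So a chain exists exactly when the eigenspaces have ranks $d_{i,j}$, and it is then unique. By (K3),
\[
 \cY[1/p]\cong\Spec R_{\bd}[1/p].
\]

We show that the completed local rings of $\cY$ at its closed points are formally smooth over $\cO$. Let $A\to A/I$ be a surjection of finite local $\cO$-algebras as above, and take an $A/I$-point of $\cY$. First lift each $\fM_i^{(0)}$ to a free $A[[u]]$-module. The submodule $\fM_i^{(j)}$ is the inverse image of a direct summand of $\fM_i^{(j-1)}/(u-\pi_{i,j})$. Such summands lift, and their inverse images are again free over $A[[u]]$. So we can lift the chain one step at a time. We then lift the isomorphism $\phi^*\fM\cong\bigoplus_i\fM_i^{(e)}$ of free modules.

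The $i$-th component of $E_\pi(u)$ is $\prod_j(u-\pi_{i,j})$, so the result is a Kisin module over $A$. By (K1) it gives a flat lift of $V_{A/I}$. Lifting the framing, we get an $A$-point of $\cY$, as required.

Hence $\cY$ is regular and flat over $\cO$, with regular special fiber. As $E$ and $\F$ are perfect, $\cY\to\Spec\cO$ is a regular morphism. By Popescu's theorem \cite{Pop}, it is Zariski locally a filtered limit of smooth affine $\cO$-schemes.

Let $\overline{\cO}$ be the integral closure of $\cO$ in $\overline{E}$, and let $\iota\colon\cY_{\overline{E}}\to\cY_{\overline{\cO}}$ be the inclusion. Smooth base change gives $R\iota_*\Z/\ell^r=\Z/\ell^r$. Therefore
\[
 H^*(X_{\bd},\Z/\ell^r)=H^*(\cY_{\overline{\cO}},\Z/\ell^r).
\]
The ring $R\otimes_{\cO}\overline{\cO}$ is a filtered colimit of complete local rings along local maps. So it is henselian local, with residue field $\overline{\F}$. By proper base change, the right side is $H^*(Y_{\bd}(M),\Z/\ell^r)$.
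\end{proof}

\section{Main theorem}\label{sec:main}

We now collect the results of the previous sections.

\begin{thm}
Let $V_{\F}$ be a $d$-dimensional representation of $G_K$ with a finite flat model, and let $M$ be its $\phi$-module.
\begin{enumerate}
\item For every effective $\mu$ and every $\delta\geq0$, the locus in $\cZ_\mu$ over which the fiber of $\Theta_\mu$ has at least two points and dimension at least $\delta$ has codimension at least $2\delta+(p-1)(d-1)$. Moreover $R\Theta_{\mu*}\IC(\cC_\mu)\cong\IC(\cZ_\mu)$.
\item For every Hodge type $\bd$,
\[
 H^m(X_{\bd},\Ql)\cong\bigoplus_{\mu\leq\mu(\bd)}
 \mathcal{H}^{m-D_{\bd}}\bigl(\IC(\cZ_\mu)\bigr)_M^{\oplus N_{\mu\bd}},
\]
where a stalk is zero if $M\notin\cZ_\mu$.
\item Suppose that $V_{\F}$ is semisimple, and that $\F$ is large enough for Lemma \ref{lem:normal}. Then $H^m(X_{\bd},\Z_\ell)=0$ for odd $m$, and $H^{2m}(X_{\bd},\Z_\ell)\cong\Z_\ell(-m)^{b_m}$, where
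\[
 \sum_mb_mt^m=\sum_{\ep\ \mathrm{dominant}}[\ep]_t\;t^{\inv(\ep)},\qquad
 \sum_mb_m=\dim W_{\bd}^\theta .
\]
\item Under the same assumption, the stalk of $\IC(\cZ_\mu)[-D_\mu]$ at $M$ lies in even degrees. It has Poincar\'e polynomial $Q_\mu(t)$ and total dimension $\dim W_\mu^\theta$. The zeta function of $\GR_{V_{\F},0}$ is $\prod_i(1-|\F|^iT)^{-m_i}$, with the $m_i$ given by \eqref{eq:zeta}.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) is Proposition \ref{prop:small}. With proper base change it gives
\[
 H^m(C_\mu(M),\cK_\mu)\cong\mathcal{H}^{m-D_\mu}\bigl(\IC(\cZ_\mu)\bigr)_M .
\]
Part (2) follows from this and Propositions \ref{prop:satake} and \ref{prop:def}. Part (3) follows from Propositions \ref{prop:paving} and \ref{prop:def}. Part (4) follows from the displayed isomorphism and Proposition \ref{prop:IC}.
\end{proof}

\begin{thebibliography}{Ima2}

\bibitem[Bar]{Bar} R. Bartlett, \emph{Potential diagonalisability of pseudo-Barsotti--Tate representations}, J. Th\'eor. Nombres Bordeaux 35 (2023).

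\bibitem[BLL]{BLL} R. Bartlett, B. V. Le Hung and B. Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, with an appendix by A. Dotto, arXiv:2604.17466.

\bibitem[Car]{Car} X. Caruso, \emph{Estimation des dimensions de certaines vari\'et\'es de Kisin}, J. Reine Angew. Math. 723 (2017).

\bibitem[CN]{CN} M. Chen and S. Nie, \emph{Connectedness of Kisin varieties associated to absolutely irreducible Galois representations}, J. Reine Angew. Math. 785 (2022); arXiv:2007.06861.

\bibitem[EG]{EG} M. Emerton and T. Gee, \emph{``Scheme-theoretic images'' of morphisms of stacks}, Algebr. Geom. 8 (2021); arXiv:1506.06146.

\bibitem[Gee]{Gee} T. Gee, \emph{A modularity lifting theorem for weight two Hilbert modular forms}, Math. Res. Lett. 13 (2006).

\bibitem[Hel]{Hel} E. Hellmann, \emph{On the structure of some moduli spaces of finite flat group schemes}, Mosc. Math. J. 9 (2009).

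\bibitem[Ima1]{Ima1} N. Imai, \emph{On the connected components of moduli spaces of finite flat models}, Amer. J. Math. 132 (2010).

\bibitem[Ima2]{Ima2} N. Imai, \emph{Ramification and moduli spaces of finite flat models}, Ann. Inst. Fourier 61 (2011); arXiv:0811.3219.

\bibitem[Kis]{Kis} M. Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).

\bibitem[Lus]{Lus} G. Lusztig, \emph{Singularities, character formulas, and a $q$-analog of weight multiplicities}, Ast\'erisque 101--102 (1983).

\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, second edition, Oxford University Press, 1995.

\bibitem[MV]{MV} I. Mirkovi\'c and K. Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007).

\bibitem[PR1]{PR1} G. Pappas and M. Rapoport, \emph{Local models in the ramified case. II. Splitting models}, Duke Math. J. 127 (2005).

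\bibitem[PR2]{PR2} G. Pappas and M. Rapoport, \emph{$\Phi$-modules and coefficient spaces}, Mosc. Math. J. 9 (2009).

\bibitem[Pop]{Pop} D. Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. 104 (1986).

\bibitem[Ray]{Ray} M. Raynaud, \emph{Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France 102 (1974).

\end{thebibliography}

\end{document}
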